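\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ddiv}{\operatorname{div}\operatorname{div}}
\newcommand{\osc}{\operatorname*{ess\,osc}}

\title[Critical points of the Lagrangian volume]{Sharp regularity and nowhere smooth solutions for the variational Hamiltonian stationary equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
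We study $C^{1,1}$ critical points of the volume of Lagrangian gradient graphs in $\C^n$, assuming neither a small Hessian nor any Sobolev regularity of the Lagrangian phase. We prove that they are analytic if $n=2$, and in every dimension if the phase is at least the critical value $(n-2)\frac\pi2$. Both results are sharp: for every $n\ge3$ we construct critical points whose phase is uniformly as close as we wish to the critical value, and whose Lipschitz gradient graphs are nowhere $C^1$. Hence the variational and the geometric Hamiltonian stationary equations are equivalent for $C^{1,1}$ potentials in dimension two, and in no higher dimension.
\end{abstract}

\maketitle

\section{Introduction}

Hamiltonian stationary Lagrangian graphs arise as critical points of volume. Unless the Hessian of the potential is restricted, however, their regularity theory starts from a different equation, which makes sense only if the phase already has a derivative. In this paper we find the sharp dimension and the sharp phase threshold at which the variational problem supplies this derivative. Beyond these thresholds, we show that even partial regularity fails.

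The gradient graph $L_u=\{(x,Du(x))\mid x\in\Omega\}\subset\C^n$ has induced metric $g=I+(D^2u)^2$ and volume $\int_\Omega V(D^2u)\,dx$, where $V(S)=\sqrt{\det(I+S^2)}$. Its Lagrangian phase is
\[
\Theta=\Theta(D^2u)=\sum_{j=1}^n\arctan\lambda_j,
\]
where $\lambda_j$ are the eigenvalues of $D^2u$.

\begin{definition}
A function $u\in C^{1,1}(\Omega)$ is a \emph{critical point} if it solves the \emph{variational Hamiltonian stationary equation}
\begin{equation}\label{var}
\int_\Omega DV(D^2u):D^2\varphi\,dx=\int_\Omega\sqrt{\det g}\;g^{ij}u_{ik}\varphi_{jk}\,dx=0\qquad\text{for all }\varphi\in C_c^\infty(\Omega).
\end{equation}
\end{definition}

For smooth $u$, this is equivalent to the \emph{geometric Hamiltonian stationary equation} \cite{Oh,CW}
\begin{equation}\label{geo}
\Delta_g\Theta=0.
\end{equation}
A weak solution of \eqref{geo} is required to have $\Theta\in W^{1,2}$, while the phase of a critical point is merely bounded and measurable. Chen-Warren \cite[Section 2]{CW} asked when the two equations are the same, and proved that they are if $\|u\|_{C^{1,1}}$ is below a dimensional constant.

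Our first theorem removes the smallness assumption at critical and supercritical phase.

\begin{theorem}\label{T1}
Let $n\ge2$ and let $u\in C^{1,1}(B_1)$ be a critical point. Suppose that $\Theta\ge(n-2)\frac\pi2$ a.e., or that $\Theta\le-(n-2)\frac\pi2$ a.e. Then $u$ is real analytic in $B_1$, and for every $k\ge1$
\begin{equation}\label{est}
\|D^2u\|_{C^k(B_{1/2})}\le C\big(k,n,\|D^2u\|_{L^\infty(B_1)}\big).
\end{equation}
\end{theorem}

The second theorem shows that all regularity can be lost once the phase is allowed to cross the critical value, by however little.

\begin{theorem}\label{T2}
Let $n\ge3$ and $\eps>0$. Let $c=\pm\frac\pi2$ if $n=3$, and let $|c|\le(n-2)\frac\pi2$ if $n\ge4$. There are $\gamma>0$ and a critical point $u$ on $\R^n$, the sum of a quadratic polynomial and a periodic $C^{1,1}$ function, such that $|\Theta-c|<\eps$ a.e., and on every ball $B\subset\R^n$
\[
\osc_B\Theta\ge\gamma,\qquad \Theta\notin W^{\sigma,1}(B)\quad\text{for all }\sigma>0.
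\]
In particular, $u$ is not $C^2$, and is not a weak solution of \eqref{geo}, on any open set.
\end{theorem}

In the plane no condition on the phase is needed.

\begin{theorem}\label{T3}
If $n=2$, every critical point $u\in C^{1,1}(B_1)$ is real analytic in $B_1$ and satisfies \eqref{est}.
\end{theorem}

\begin{remark}
Bhattacharya-Orriols-Skorobogatova \cite{BOS} proved that a $C^{1,1}$ weak solution of \eqref{geo} is smooth off a closed set of dimension at most $n-5$. Such a set is removable for \eqref{var}, so these solutions are critical points. By Theorems \ref{T2} and \ref{T3}, the converse holds for $n=2$ and fails for every $n\ge3$. The singular set of a critical point can be the whole domain.
\end{remark}

\begin{remark}
Lawson-Osserman \cite[Conjecture 2.1]{LO} conjectured that a Lipschitz graph whose area is critical under vertical variations is stationary under all variations. Hirsch-Mooney-Tione \cite{HMT} proved this for two-dimensional graphs. Equation \eqref{var} expresses criticality under vertical \emph{Hamiltonian} variations, so one can ask whether it implies stationarity under all Hamiltonian flows of $\C^n$. Theorems \ref{T1} and \ref{T3} give a positive answer under their hypotheses. For $n\ge3$ the answer is negative in general; see Proposition \ref{notstat}.
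\end{remark}

We now describe the closest earlier work. For $C^{1,1}$ weak solutions of \eqref{geo}, smoothness was proved by Chen-Warren \cite{CW} at supercritical phase, by Bhattacharya-Warren \cite{BW} for $n=2$, and by Bhattacharya \cite{Bh} for $n\le4$. Bhattacharya-Ogden \cite{BO}, whose paper is our starting point, reached the critical phase. They also found the optimal H\"older exponent $\frac13$ for $Du$ at supercritical phase. Ding \cite{Di} treats Lagrangian currents with harmonic phase. These results, like \cite{BOS}, assume that the phase is weakly differentiable. For \eqref{var}, regularity was known if the Hessian is small or nearly continuous \cite{CW,BCW}, and partial regularity was known where the integrand is uniformly convex \cite{BS}. The singular solutions of \cite{BO} have smooth gradient graphs, and those of \cite{BOS} are singular in codimension five.

Nowhere $C^1$ Lipschitz critical points were constructed by M\"uller-\v Sver\'ak \cite{MS} for a quasiconvex integrand and by Sz\'ekelyhidi \cite{Sz} for a polyconvex one. In both cases the integrand is built around a chosen configuration of matrices. Here it is prescribed, and the main difficulty is to find a configuration.

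\subsection{Main ideas: critical and supercritical phase}
Subtracting the special Lagrangian calibration \cite{HL} of phase $c$ from the volume turns \eqref{var} into $\partial_{ij}\big((\Theta-c)a^{ij}\big)=0$. The matrix $a$ is positive definite if $(n-2)\frac\pi2\le c\le\Theta$. Thus $\Theta-c$ is a nonnegative adjoint solution in the sense of Bauman \cite{Ba} and Fabes-Stroock \cite{FS}. Such functions can be discontinuous, but they satisfy doubling and reverse H\"older inequalities. Combined with the convexity of the level sets of $\Theta$, these show that on a smaller ball either $u$ is smooth or the infimum of the phase increases by a fixed amount.

\subsection{Main ideas: singular solutions}
We regard \eqref{var} as a differential inclusion for the pair $(D^2u,DV(D^2u))$. Adding a thin layer of exact solution moves the average of this pair along an explicit vector field. We find a state at which a positive combination of these fields is an infinitesimal rotation, and show that this property is nondegenerate. The rotation orbit then plays the role of the $T_N$ configurations in \cite{MS,Sz}. The state has Hessian close to a large multiple of $\operatorname{diag}(1,1,-1)$, and after two scaling limits the verification reduces to an identity for trigonometric polynomials. We conclude with the Baire category method of \cite{Ki,DS}.

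\subsection{Main ideas: two dimensions}
In the plane the matrix $a$ is positive definite for $c=0$ even if $\Theta$ changes sign. This produces a family of quasiregular maps $\Phi+itz$, $t\in\R$, of the kind studied in \cite{AN}; quasiconformal maps are also a main tool in \cite{HMT}. Every singular point of $u$ is a branch point of one of these maps. We deduce that a nonempty singular set has an isolated point, which is then removable.

\subsubsection{Discussion}
We do not decide whether Theorem \ref{T2} holds for $n=3$ and $|c|<\frac\pi2$. Nor do we decide whether, at subcritical phase and for $n\ge3$, stationarity under all Hamiltonian flows forces $\Theta\in W^{1,2}$.

\subsection*{Organization}
Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{S2}, \ref{S3} and \ref{S4}, respectively. Section \ref{S3} uses only the notation of Section \ref{S2}.

\section{Regularity at critical and supercritical phase}\label{S2}

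\subsection*{Notation}
We write $\Sym_n$ for the symmetric $n\times n$ matrices, with $A:B=\operatorname{tr}(AB)$, $|A|^2=A:A$, $A(\xi,\xi)=A\xi\cdot\xi$, and operator norm $\|A\|$. We have
\begin{equation}\label{basic}
\det(I+iS)=Ve^{i\Theta},\qquad DV=VS(I+S^2)^{-1},\qquad D\Theta=(I+S^2)^{-1}.
\end{equation}
Along a line $S+t\,\xi\otimes\xi$ the function $Ve^{i\Theta}$ is affine, so $V''=V(\Theta')^2$. That is,
\begin{equation}\label{LH}
D^2V(S)[\xi\otimes\xi,\xi\otimes\xi]=V(S)\big((I+S^2)^{-1}(\xi,\xi)\big)^2>0\qquad(\xi\neq0).
\end{equation}

In this section $u$ is a critical point on $B_1$ with $\|D^2u\|\le K$, all balls lie in $B_1$, and constants depend only on $n$ and $K$. We fix a number $c$ such that either
\begin{enumerate}
\item[(i)] $(n-2)\frac\pi2\le c\le\Theta$ a.e.\ in $B_1$, or
\item[(ii)] $n=2$ and $c=0$.
\end{enumerate}
Set $\theta=\Theta-c$ and $q=1+\frac1n$. In both cases $|\theta|<\pi$. The hypotheses are preserved by the rescalings $r^{-2}u(x_0+rx)$.

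\begin{lemma}\label{adj}
There is a measurable symmetric matrix $a$ with $C^{-1}I\le a\le CI$ such that
\begin{equation}\label{adjeq}
\int\theta\,a:D^2\varphi\,dx=0\qquad\text{for all }\varphi\in W^{2,1}_0(B_1).
\end{equation}
\end{lemma}

\begin{proof}
The function $N(S)=\operatorname{Re}\big(e^{-ic}\det(I+iS)\big)=V\cos\theta$ is a linear combination of minors. Hence \eqref{var} also holds with $V-N$ in place of $V$. By \eqref{basic},
\[
D(V-N)=V(I+S^2)^{-1}\big[\sin\theta\,I+(1-\cos\theta)S\big]=\theta\,a,
\]
where $a$ depends continuously on $(S,c)$. With $\vartheta_j=\arctan\lambda_j$, its eigenvalues are
\[
\frac{\sin(\theta/2)}{\theta/2}\;V\cos\vartheta_j\,\cos\Big(\vartheta_j-\frac\theta2\Big).
\]
In case (i), $\theta\ge0$ and $\frac\pi2>\vartheta_j>\Theta-(n-1)\frac\pi2\ge\theta-\frac\pi2$. In case (ii), $\vartheta_j-\frac\theta2=\pm\frac12(\vartheta_1-\vartheta_2)$. In both cases $|\vartheta_j-\frac\theta2|<\frac\pi2$, so $a>0$. The bounds are uniform because the pairs $(S,c)$ in question form a compact set.
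\end{proof}

In case (i), the next lemma is the standard theory of adjoint solutions \cite{Ba,FS}. We include the proof.

\begin{lemma}\label{RH}
For concentric balls,
\begin{equation}\label{rh}
\fint_{B_{r/2}}\theta^2\le C\Big(\fint_{B_r}|\theta|\Big)^q.
\end{equation}
In case (i) we also have $\int_{B_r}\theta\le C\int_{B_{r/4}}\theta$.
\end{lemma}

\begin{proof}
Take $r=1$, and let $0\le\zeta\in C_c^\infty(B_{3/4})$ equal $1$ on $B_{1/2}$.

In case (i), let $f\in C^\infty(\overline{B_1})$ be positive. Let $\psi$ be the smooth convex solution of $\det D^2\psi=f^n$ with zero boundary values \cite{CNS}. Alexandrov's estimate gives $|\psi|+|D\psi|\le C\|f\|_{L^n}$ in $B_{3/4}$, and the arithmetic-geometric mean inequality gives $a:D^2\psi\ge f/C$. Testing \eqref{adjeq} with $\zeta\psi$, we get $\int_{B_{1/2}}\theta f\le C\|f\|_{L^n}\int_{B_1}\theta$. By duality, $\|\theta\|_{L^{n/(n-1)}(B_{1/2})}\le C\|\theta\|_{L^1(B_1)}$. This implies \eqref{rh}, since $\theta$ is bounded and $q\le\frac n{n-1}\le2$.

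Next take $\varphi=(1-|x|^2)^2$, for which $D^2\varphi=8x\otimes x-4(1-|x|^2)I$. Then $a:D^2\varphi\ge1/C$ in $B_1\setminus B_s$ for some $s=s(n,K)<1$. So $\int_{B_1}\theta\le C\int_{B_s}\theta$, and iteration gives the doubling inequality.

In case (ii), uniformly elliptic equations in the disc with measurable coefficients are solvable in $W^{2,2}\cap W_0^{1,2}$ \cite{Ta}. Thus there is $\psi$ with $a:D^2\psi=\theta\mathbf 1_{B_{1/2}}$ and $\|\psi\|_{W^{1,4}}\le C\|\psi\|_{W^{2,2}}\le C\|\theta\|_{L^2(B_{1/2})}$. Testing with $\zeta\psi$ gives
\[
\int_{B_{1/2}}\theta^2\le C\|\theta\|^2_{L^{4/3}(B_1)}\le C\Big(\int_{B_1}|\theta|\Big)^{3/2}.\qedhere
\]
\end{proof}

We now transfer this gain from the phase to the Hessian. Fix $p=1+\frac1{2n}\in(1,q)$. For a ball $B$, let
\[
S_B=\fint_BD^2u,\qquad E(B)=\Big(\fint_B|D^2u-S_B|^p\Big)^{1/p}.
\]

\begin{lemma}\label{hess}
\begin{enumerate}
\item[(a)] If $\|S\|\le K$ and $h=|D^2u-S|$, then
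\[
\fint_{B_{r/4}}h^{2n}\le C\Big(\fint_{B_r}h+|\Theta(S)-c|\Big)^q.
\]
\item[(b)] For every $\eps_1>0$ there are $\rho,\eps_0>0$ such that, if $\fint_{B_1}|\theta|\le\eps_0$, then $E(B)+|\Theta(S_B)-c|\le\eps_1$ for all $B=B_\rho(x)$ with $x\in B_{3/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $|c|\le n\arctan K$. The operator
\[
F(X)=\inf\{D\Theta(Y):(X-Y)\mid\Theta(Y)=c,\ \|Y\|\le3K\}
\]
is concave and uniformly elliptic. Since $c\ge(n-2)\frac\pi2$, the set $\{\Theta\ge c\}\subset\Sym_n$ is convex \cite{Yu}. Hence $F(X)=0$ whenever $\Theta(X)=c$ and $\|X\|\le3K$. If $\|X\|\le K$, then $\Theta(X-tI)=c$ for some $|t|\le2K$, and $|t|\le C|\Theta(X)-c|$. Therefore
\begin{equation}\label{Fb}
|F(X)|\le C|\Theta(X)-c|\qquad\text{if }\|X\|\le K.
\end{equation}
For any quadratic polynomial $Q$, Caffarelli's $W^{2,2n}$ estimate for concave operators \cite[Theorem 7.1]{CC} gives
\begin{equation}\label{w2p}
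\fint_{B_{s/2}}|D^2(u-Q)|^{2n}\le C\Big(s^{-2}\sup_{B_s}|u-Q|\Big)^{2n}+C\fint_{B_s}|F(D^2u)-F(D^2Q)|^{2n}.
\end{equation}
(Continuity of $F(D^2u)$ is not needed: approximate it in $L^{2n}$ and use the Alexandrov-Bakelman-Pucci estimate.)

For (a), take $s=r/2$ and $D^2Q=S$. By the Sobolev-Poincar\'e inequality, the affine part of $Q$ can be chosen so that the first term on the right is at most $C(\fint_{B_s}h^n)^2\le C(\fint_{B_r}h)^2$. By \eqref{Fb}, the last integrand is at most $C\theta^2+C|\Theta(S)-c|^2$. Now use \eqref{rh} and $|\theta|\le Ch+|\Theta(S)-c|$.

For (b), assume $u(0)=|Du(0)|=0$ and solve $F(D^2v)=0$ in $B_1$ with $v=u$ on $\partial B_1$. The Alexandrov-Bakelman-Pucci and Evans-Krylov estimates \cite{CC} give $|u-v|\le C\eps_0^{1/n}$ and $\|v\|_{C^{2,\alpha}(B_{7/8})}\le C$. Let $Q$ be the second order Taylor polynomial of $v$ at $x$, and take $s=2\rho<\frac18$. The right side of \eqref{w2p} is at most $C(\rho^\alpha+\rho^{-2}\eps_0^{1/n})^{2n}+C\rho^{-n}\eps_0$. Also, $|\Theta(S_B)-c|\le CE(B)+\rho^{-n}\eps_0$. Choose $\rho$ small and then $\eps_0$ small.
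\end{proof}

\begin{proposition}\label{epsreg}
There is $\eps_0(n,K)>0$ such that, if $\fint_{B_1}|\theta|\le\eps_0$, then $u$ is analytic in $B_{1/2}$ and \eqref{est} holds.
\end{proposition}

\begin{proof}
We claim that there are $\tau,\eps\in(0,\frac14)$ such that, for $B=B_r(x)$,
\begin{equation}\label{decay}
E(B)\le\eps^2\ \text{ and }\ |\Theta(S_B)-c|\le\eps\quad\Longrightarrow\quad E(B_{\tau r}(x))\le\tfrac12E(B).
\end{equation}
Rescale so that $B=B_1$, and write $S=S_B$, $E=E(B)$, $h=|D^2u-S|$. Let $\mu>\eps$. If $\eps$ is small, then $\fint_{B_s(y)}h^p<\eps^p$ for all $y\in B_{1/2}$ and $\frac1{40}\le s\le\frac12$. So for a.e.\ $y\in B_{1/2}$ with $h(y)>\mu$ there is a largest $s<\frac1{40}$ with $\fint_{B_s(y)}h^p=\eps^p$. For this $s$ we have $\fint_{B_{20s}(y)}h\le\eps$, and Lemma \ref{hess}(a) gives
\[
\int_{B_{5s}(y)}h^{2n}\le C\eps^qs^n\le C\eps^{q-p}\int_{B_s(y)}h^p.
\]
By the Vitali covering lemma, $\int_{B_{1/2}\cap\{h>\mu\}}h^{2n}\le C\eps^{q-p}E^p$. Hence
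\[
\|h^2\|_{L^p(B_{1/2})}\le\omega E,\qquad\text{where }\omega^p=C\big(\mu^p+\mu^{2p-2n}\eps^{q-p}\big).
\]

Let $w=u-\frac12S(x,x)$. Expanding $DV$ at $S$, we write \eqref{var} as $\mathcal Lw=\ddiv f$ with $|f|\le Ch^2$. By \eqref{LH}, $\mathcal L$ is the square of a uniformly elliptic second order operator with constant coefficients. By the Calder\'on-Zygmund estimate, $w=w_1+w_2$ in $B_{1/2}$, where $\mathcal Lw_1=0$ and $\|D^2w_2\|_{L^p(B_{1/2})}\le C\omega E$. If $\omega\le1$, interior estimates give $|D^3w_1|\le CE$ in $B_{1/4}$. Therefore
\[
E(B_\tau)\le C(\tau+\tau^{-n/p}\omega)E.
\]
Choosing $\tau$, $\mu$ and $\eps$ small, in this order, proves \eqref{decay}.

Apply Lemma \ref{hess}(b) with $\eps_1$ much smaller than $\eps^2\tau^n$. For $x\in B_{3/4}$, induction gives $E(B_{\tau^j\rho}(x))\le2^{-j}\eps_1$ for all $j$. Indeed, consecutive averages of $D^2u$ differ by at most $\tau^{-n}2^{-j}\eps_1$, so the hypotheses of \eqref{decay} persist. By Campanato's criterion, $D^2u$ is H\"older continuous in $B_{2/3}$ with a uniform bound. A $C^2$ critical point is analytic \cite[Theorem 1.3]{CW}, and so solves \eqref{geo}. Schauder estimates, applied in turn to \eqref{geo} and to the equation $\sum\arctan\lambda_j=\Theta$, give \eqref{est}.
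\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Replacing $u$ by $-u$ if necessary, assume $\Theta\ge(n-2)\frac\pi2$. Let $c=\operatorname{ess\,inf}_{B_1}\Theta$, so that (i) holds. We show that, for some $\eps_2(n,K)\in(0,\eps_0)$, either
\begin{equation}\label{gain}
\operatorname*{ess\,inf}_{B_{1/16}}\Theta\ge\operatorname*{ess\,inf}_{B_1}\Theta+\eps_2,
\end{equation}
or $u$ is analytic in $B_{1/16}$ with uniform estimates.

If \eqref{gain} fails, $\theta$ has a Lebesgue point $x\in B_{1/16}$ with $\theta(x)<\eps_2$. Let $m(r)=\fint_{B_r(x)}\theta$, and suppose $m(r)=\eps_0$ for some $r\le\frac14$. By Proposition \ref{epsreg}, $\theta$ is a smooth nonnegative solution of the uniformly elliptic equation $\Delta_g\theta=0$ in $B_{r/2}(x)$. The doubling inequality and Moser's Harnack inequality give
\[
\eps_0=m(r)\le Cm(r/4)\le C\theta(x)\le C\eps_2,
\]
which is false for small $\eps_2$. Since $m$ is continuous and $m(0+)<\eps_0$, we get $m(\frac14)<\eps_0$. Proposition \ref{epsreg} now gives analyticity and estimates in $B_{1/8}(x)\supset B_{1/16}$.

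Given $x_0\in B_1$, apply this alternative to the balls centered at $x_0$ with radii $16^{-j}(1-|x_0|)$. The phase ranges in an interval of length $\pi$, so \eqref{gain} fails for some $j\le\pi/\eps_2$. The theorem follows.
\end{proof}

\section{Singular solutions}\label{S3}

We work in dimension three until the last step of the proof of Theorem \ref{T2}. A \emph{state} is a pair $Z=(S,A)\in\Sym_3\times\Sym_3\cong\R^{12}$, and we put $\Theta(Z)=\Theta(S)$. We look for $u$ and $A$ with
\[
\ddiv A=0,\qquad (D^2u,A)\in\mathcal K:=\{(S,DV(S))\mid S\in\Sym_3\}\quad\text{a.e.}
\]
A \emph{wave direction} with normal $\xi\ne0$ is a pair $(a\,\xi\otimes\xi,B)$ with $a\in\R$ and $B(\xi,\xi)=0$.

By \eqref{LH}, for given $Z=(S,A)$ and $\xi$ there is at most one \emph{amplitude} $a\in\R$ with
\begin{equation}\label{jump}
DV(S+a\,\xi\otimes\xi)(\xi,\xi)=A(\xi,\xi).
\end{equation}
It exists on an open set of $(Z,\xi)$ and is smooth there. On this set define
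\[
P_\xi(Z)=\big(S+a\,\xi\otimes\xi,\ DV(S+a\,\xi\otimes\xi)\big)\in\mathcal K,\qquad X_\xi(Z)=P_\xi(Z)-Z.
\]
Then $X_\xi(Z)$ is a wave direction, and
\begin{equation}\label{retr}
P_\xi\big(Z+tX_\xi(Z)\big)=P_\xi(Z)\qquad\text{for all }t\in\R.
\end{equation}
Rotations $R$ about the $x_3$-axis act isometrically on states by $(S,A)\mapsto(RSR^T,RAR^T)$. They preserve $\mathcal K$, the phase, and the set of wave directions. Let $T(Z)$ be the generator of this action.

We say that vectors \emph{positively span} a space if every element is a nonnegative combination of them. Equivalently, no nonzero linear functional is nonnegative on all of them. For finitely many vectors this is an open condition. The following proposition is the main step.

\begin{proposition}\label{config}
For every $\eps>0$ there are a state $Z_0$ and normals $\xi_1,\dots,\xi_N$, with nonzero amplitudes, such that
\begin{enumerate}
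\item[(a)] $X_{\xi_1}(Z_0),\dots,X_{\xi_N}(Z_0)$ and $\pm T(Z_0)$ positively span $\R^{12}$;
\item[(b)] the phases of $Z_0$ and of all $P_{\xi_i}(Z_0)$ lie in $(\frac\pi2-\eps,\frac\pi2+\eps)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Use the rotation equivariant coordinates $(S,\delta)$, where $\delta=A-DV(S)$, and set
\[
G(S,a,\xi)=V(S+a\,\xi\otimes\xi)-V(S)-a\,DV(S)(\xi,\xi).
\]
In these coordinates, equation \eqref{jump} and the tangent vector $X_\xi(Z)$ at $Z$ become
\begin{equation}\label{field}
\partial_aG=\delta(\xi,\xi),\qquad X=(a\,\xi\otimes\xi,\ D_SG-\delta).
\end{equation}
For any function $G(S,a,\xi)$, define a \emph{configuration} to be a point $(S,\delta)$ with finitely many solutions $(a_i,\xi_i)$ of the first equation in \eqref{field}, such that $\partial_a^2G\ne0$ at each, and the corresponding vectors $X$ together with $\pm T$ positively span. By the implicit function theorem, a configuration survives a $C^2$ small perturbation of $G$, after a small change of the $a_i$.

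\smallskip
\emph{Step 1: Large Hessians.} Where $\det S<0$, as $\Lambda\to\infty$,
\[
V(\Lambda S)=-\Lambda^3\det S+\tfrac12\Lambda\,|\det S|\,|S^{-1}|^2+O(\Lambda^{-1}),
\]
locally uniformly with all derivatives. Write $\eta=S^{-1}\xi$. Then
\[
\det(S+a\,\xi\otimes\xi)=(1+a\,\xi\cdot\eta)\det S,\qquad (S+a\,\xi\otimes\xi)^{-1}=S^{-1}-\frac{a\,\eta\otimes\eta}{1+a\,\xi\cdot\eta}.
\]
Terms affine in $a$ do not contribute to $G$. Hence, on $\{\det S<0,\ 1+a\,\xi\cdot\eta>0\}$, the functions $\frac1{4\Lambda}G(\Lambda S,\Lambda a,\xi)$ converge locally smoothly to
\[
G_\infty(S,a,\xi)=\frac{|\det S|\,|\eta|^4\,a^2}{8(1+a\,\xi\cdot\eta)}.
\]
The substitution $(S,\delta,a)\mapsto(\Lambda S,4\delta,\Lambda a)$ turns a configuration for the rescaled function into one for $G$.

It is enough to find a configuration for $G_\infty$ with $\delta\ne0$ and with $S$ of signature $(+,+,-)$. Indeed, the matrices $S+a_i\xi_i\otimes\xi_i$ then have the same signature, so all the phases in (b) tend to $\frac\pi2$ as $\Lambda\to\infty$. After fixing a large $\Lambda$, we move the $\xi_i$ slightly so that $\delta(\xi_i,\xi_i)\ne0$, which makes the amplitudes nonzero.

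\smallskip
\emph{Step 2: Large amplitudes and nearly null normals.} The function $G_\infty$ is homogeneous of degree one in $(S,a)$, and
\begin{equation}\label{DG}
D_SG_\infty=G_\infty\Big[S^{-1}-\frac{2}{|\eta|^2}\big(\eta\otimes S^{-1}\eta+S^{-1}\eta\otimes\eta\big)+\frac{a\,\eta\otimes\eta}{1+a\,\xi\cdot\eta}\Big].
\end{equation}
Let $J=\operatorname{diag}(1,1,-1)$, $E_1=\operatorname{diag}(1,-1,0)$ and $E_2=e_1\otimes e_2+e_2\otimes e_1$. Let $\Pi$ be the orthogonal projection onto the five-dimensional space $W=J^\perp\subset\Sym_3$. For small $h>0$ and $S$ near $J$, use the equivariant coordinates
\[
(s,d,k,m)=\big(h^{-1}\Pi S,\ \ h^{-2}\log|\det S|,\ \ h\,\Pi\delta,\ \ \delta:S\big)\in W\times\R\times W\times\R.
\]
We work at the point
\[
(s,d,k,m)=\big(4E_1-8E_2,\ 0,\ E_1,\ \tfrac83\big).
\]
There $S=J+O(h)$ and $\delta=h^{-1}E_1+O(1)$. The generator of rotations sends $E_1$ to $2E_2$ and $E_2$ to $-2E_1$, so
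\[
T=(16E_1+8E_2,\ 0,\ 2E_2,\ 0).
\]
For small $h$ the form $\delta$ is indefinite. Taking a null vector of $\delta$ as normal, with $a=0$, gives the vector
\[
X_0=\big(0,\ 0,\ -E_1,\ -\tfrac83\big).
\]

Next let $\xi_\phi=(\cos\phi,\sin\phi,1)$ and $\eta_\phi=J\xi_\phi$. Both $\xi_\phi\otimes\xi_\phi$ and $\eta_\phi\otimes\eta_\phi$ lie in $W$. Fix $\phi$ and $|\kappa|<\frac12$. Changing the last entry of $\xi_\phi$ by $O(h)$, we obtain $\xi$ with $\xi\cdot\eta=h\kappa$. Write $a=\alpha/h$. Since $|\eta|^2=2+O(h)$,
\[
G_\infty=(1+O(h))\,\frac{\alpha^2}{2h^2(1+\alpha\kappa)},
\]
where the first factor does not depend on $\alpha$. After multiplication by $h$, the equation $\partial_aG_\infty=\delta(\xi,\xi)$ tends to
\[
\frac{\alpha+\frac12\kappa\alpha^2}{(1+\alpha\kappa)^2}=b,\qquad b:=\cos2\phi.
\]
This has a simple root with $1+\alpha\kappa=(1-2\kappa b)^{-1/2}$, and
\begin{equation}\label{alpha}
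\alpha=b+\tfrac32\kappa b^2+O(\kappa^2).
\end{equation}
The root persists for small $h$. By homogeneity, the $m$-component of $X$ is
\[
S:D_SG_\infty+a\,\partial_aG_\infty-m=G_\infty-m.
\]
Using \eqref{DG} for the $k$-component, we find that as $h\to0$ the vector $h^2X$ tends, in the coordinates $(s,d,k,m)$, to
\[
X_{\phi,\kappa}=\Big(\alpha\,\xi_\phi\otimes\xi_\phi,\ \ \alpha\kappa,\ \ \frac{\alpha^3\,\eta_\phi\otimes\eta_\phi}{2(1+\alpha\kappa)^2},\ \ \frac{\alpha^2}{2(1+\alpha\kappa)}\Big).
\]
It remains to show that $X_0$, $\pm T$ and the $X_{\phi,\kappa}$ positively span. Finitely many of them then do so, and these give a configuration for $G_\infty$ when $h$ is small.

\smallskip
\emph{Step 3: The limit vectors.} The part of frequency two in $\phi$ of both $\xi_\phi\otimes\xi_\phi$ and $\eta_\phi\otimes\eta_\phi$ is $\frac12(\cos2\phi\,E_1+\sin2\phi\,E_2)$. The parts of frequency zero and one do not contribute to the following average:
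\[
\frac1{2\pi}\int_0^{2\pi}X_{\phi,0}\,(1+\sin4\phi)\,d\phi=\big(\tfrac14E_1+\tfrac18E_2,\ 0,\ \tfrac3{32}E_1+\tfrac1{32}E_2,\ \tfrac14\big).
\]
Therefore
\begin{equation}\label{key}
\frac1{2\pi}\int_0^{2\pi}X_{\phi,0}\,(1+\sin4\phi)\,d\phi+\frac3{32}X_0=\frac1{64}T.
\end{equation}

Let $\ell=(\ell_1,\ell_2,\ell_3,\ell_4)\in W\times\R\times W\times\R$ be a functional that is nonnegative on $X_0$, $\pm T$ and all $X_{\phi,\kappa}$. Then $\ell(T)=0$, and \eqref{key} forces $\ell(X_{\phi,0})=0$ for every $\phi$. So $\kappa\mapsto\ell(X_{\phi,\kappa})$ has a minimum at $\kappa=0$, and its derivative vanishes there. Put $f_1=\ell_1(\xi_\phi,\xi_\phi)$ and $f_3=\ell_3(\eta_\phi,\eta_\phi)$. By \eqref{alpha}, the two conditions read
\[
bf_1+\tfrac12b^3f_3+\tfrac12b^2\ell_4=0,\qquad \tfrac32b^2f_1+b\,\ell_2+\tfrac54b^4f_3+b^3\ell_4=0.
\]
Eliminating $f_1$ gives
\[
b\,\ell_2+\tfrac14b^3\ell_4+\tfrac12b^4f_3=0\qquad\text{for all }\phi.
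\]
Letting $b=\cos2\phi$ tend to zero, we get first $\ell_2=0$ and then $\ell_4=0$. Hence $f_3\equiv0$ and $f_1\equiv0$. A quadratic form that vanishes on the null cone of $J$ is a multiple of $J$. Since $\ell_1,\ell_3\in W$, we conclude that $\ell=0$.
\end{proof}

From now on we fix $\eps\in(0,1)$ and the data of Proposition \ref{config}, and write $Z_0=(S_0,A_0)$.

\begin{lemma}\label{open}
There are $t_0,\gamma\in(0,1)$ and a bounded open set $\mathcal U\ni Z_0$, with $|\Theta-\frac\pi2|<\eps$ on $\overline{\mathcal U}$, having the following property. Every point of $\mathcal U$ can be written as $Z+tX$ with $0\le t<1$, where $X$ is a wave direction and
\[
Z+X\in\mathcal K,\qquad Z+t'X\in\mathcal U\ \text{ for }-t_0\le t'<1,\qquad |\Theta(Z+\tfrac12X)-\Theta(Z)|\ge3\gamma.
\]
\end{lemma}

\begin{proof}
Write $X_i=X_{\xi_i}$. By Proposition \ref{config}(a), there is $\beta>0$ such that $\max_iX_i(Z_0)\cdot z\ge2\beta|z|$ for all $z\perp T(Z_0)$. Let $\mathcal B$ be an open ball about $Z_0$ of small radius $\rho$. We may assume that on $\overline{\mathcal B}$ the $X_i$ are defined, have nonzero amplitudes, and satisfy $|X_i-X_i(Z_0)|\le\beta$, and that (b) holds at every point of $\overline{\mathcal B}$. Define the open sets
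\[
\mathcal V_i=\{Z\in\mathcal B\mid Z-t_0X_i(Z)\in\mathcal B\}.
\]
For small $t_0$, their rotations cover $\mathcal B$. To see this, rotate a given $Z\in\mathcal B$ so that $Z_0$ is a closest point to it on the orbit of $Z_0$. Then $z=Z-Z_0$ satisfies $z\perp T(Z_0)$ and $|z|<\rho$. For some $i$,
\[
|z-t_0X_i(Z)|^2\le|z|^2-2\beta t_0|z|+Ct_0^2.
\]
The right side is convex in $|z|$. For small $t_0$ it is less than $\rho^2$ at $|z|=0$ and at $|z|=\rho$. Hence $Z\in\mathcal V_i$.

Let $\mathcal U$ be the union of all rotations of the sets $\{Z+tX_i(Z)\mid Z\in\mathcal V_i\}$, for $1\le i\le N$ and $0\le t<1$. By \eqref{retr}, the map $Z\mapsto Z+tX_i(Z)$ is a homeomorphism of the domain of $P_{\xi_i}$, with inverse $Y\mapsto(Y-tP_{\xi_i}(Y))/(1-t)$. So $\mathcal U$ is open. It contains $\mathcal B$, and hence contains $Z+t'X_i(Z)$ for $Z\in\mathcal V_i$ and $-t_0\le t'\le0$. Since the amplitudes are nonzero, $\Theta$ is strictly monotone along each segment from $Z$ to $P_{\xi_i}(Z)$. Both statements on the phase follow from this and the compactness of $\overline{\mathcal B}$.
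\end{proof}

\begin{lemma}\label{wave}
Let $X$ be a wave direction with unit normal $\xi$, let $H$ be a smooth periodic function with mean zero, and let $\chi\in C_c^\infty(\R^3)$. There are smooth $w_\lambda$, $A_\lambda$, supported in $\operatorname{supp}\chi$, such that $\ddiv A_\lambda=0$ and
\[
(D^2w_\lambda,A_\lambda)=\chi(x)H(\lambda x\cdot\xi)X+O(\lambda^{-1})\qquad\text{as }\lambda\to\infty.
\]
\end{lemma}

\begin{proof}
Write $X=(a\,\xi\otimes\xi,B)$ and $H=\widetilde H''$ with $\widetilde H$ periodic. Take $w_\lambda=a\lambda^{-2}\chi\widetilde H(\lambda x\cdot\xi)$. The matrix $B$ is a sum of terms $v\otimes v'+v'\otimes v$ with $v\perp\xi$, and we may treat each separately. Let $\psi=\lambda^{-1}\chi\widetilde H'(\lambda x\cdot\xi)$. The field $U=v\,\partial_\xi\psi-\xi\,\partial_v\psi$ is divergence free and equals $\chi H(\lambda x\cdot\xi)v+O(\lambda^{-1})$. Take $A_\lambda=U\otimes v'+v'\otimes U$.
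\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\Omega=(0,1)^3$. Let $\mathcal X_0$ be the set of maps $Y=(D^2u,A):\Omega\to\mathcal U$ such that $\ddiv A=0$, and $u-\frac12S_0(x,x)$ and $A-A_0$ are smooth with compact support in $\Omega$. It contains the constant map $Z_0$. Its weak closure $\mathcal X$ in $L^2$ is compact and metrizable. The inclusion of $\mathcal X$ into $L^2$ with the norm topology is a pointwise limit of mollifications, which are continuous. By Baire's theorem, its points of continuity form a residual set $\mathcal G\subset\mathcal X$. Each element of $\mathcal G$ is a strong limit of elements of $\mathcal X_0$, and so takes values in $\overline{\mathcal U}$.

\smallskip
\emph{Step 1: Elements of $\mathcal G$ are solutions.} Let $Y\in\mathcal X_0$ and $x_0\in\Omega$. Write $Y(x_0)=Z+tX$ as in Lemma \ref{open}, and put $X'=t_0(1-t)X$. Then
\[
Y(x_0)+[-1,1]X'\subset\mathcal U,\qquad|X'|\ge t_0\dist(Y(x_0),\mathcal K).
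\]
Apply Lemma \ref{wave} to $X'$, with $H=\sin$ and with $0\le\chi\le1$ supported in any sufficiently small ball about $x_0$. Since $\mathcal U$ is open, adding this wave to $Y$ gives an element of $\mathcal X_0$ for large $\lambda$. We do this on finitely many disjoint small balls that nearly fill $\Omega$. We obtain $Y_\lambda\in\mathcal X_0$ with
\[
Y_\lambda\rightharpoonup Y,\qquad\liminf_{\lambda\to\infty}\|Y_\lambda-Y\|_{L^2}\ge\tfrac{t_0}4\|\dist(Y,\mathcal K)\|_{L^2}.
\]
Now let $Y\in\mathcal G$, and take $Y_j\in\mathcal X_0$ with $Y_j\rightharpoonup Y$. By the above, there are $Y_j'\in\mathcal X_0$ with $Y_j'\rightharpoonup Y$ and $\|Y_j'-Y_j\|_{L^2}\ge\frac{t_0}8\|\dist(Y_j,\mathcal K)\|_{L^2}$. Both sequences converge strongly to $Y$. Hence $Y\in\mathcal K$ a.e.

\smallskip
\emph{Step 2: A generic element is irregular.} Fix a ball $B\subset\Omega$, $\sigma\in(0,1)$ and $M>0$, and consider the two bounds
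\begin{equation}\label{bounds}
\osc_B\Theta\le\gamma,\qquad\|\Theta\|_{W^{\sigma,1}(B)}\le M.
\end{equation}
We show that the elements of $\mathcal G$ satisfying either one form a nowhere dense set in $\mathcal X$.

First, each bound passes from a sequence $Y_j\in\mathcal G$ to a weak limit $Y\in\mathcal X_0$. Indeed, $\det(I+iD^2u_j)\rightharpoonup\det(I+iD^2u)$ by the weak continuity of minors, and all the phases lie in $(\frac\pi2-1,\frac\pi2+1)$. The first bound says that this determinant takes values in a closed convex sector of opening $\gamma$, and this property is preserved in the limit. Under the second bound, a subsequence of the phases converges in $L^1(B)$ to some $\Theta_\infty$ obeying the same bound. Then $e^{-i\Theta_\infty}\det(I+iD^2u)\ge0$, so $\Theta_\infty=\Theta(D^2u)$.

Since $\mathcal X_0$ is dense, it remains to approximate a given $Y\in\mathcal X_0$ weakly by elements of $\mathcal X_0$ that violate both bounds. Take $x_0\in B$ and write $Y(x_0)=Z+tX$ as before. Choose $H$ with mean zero such that $-t_0<t+H<1$, and $t+H$ takes each of the values $0$ and $\frac12$ on an interval. Add to $Y$ the wave of Lemma \ref{wave}, with $0\le\chi\le1$ supported in a small ball and equal to $1$ near $x_0$. For large $\lambda$ this gives $Y_\lambda\in\mathcal X_0$, and $Y_\lambda\rightharpoonup Y$. Near $x_0$ there are two families of slabs, of fixed volume fractions and spacing $O(\lambda^{-1})$, on which the phase is within $\gamma/2$ of $\Theta(Z)$ and of $\Theta(Z+\frac12X)$, respectively. So the oscillation is at least $2\gamma$. Moreover, no subsequence of the phases converges in $L^1(B)$, so their $W^{\sigma,1}(B)$ norms tend to infinity.

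Taking countably many $B$, $\sigma$ and $M$, we find $Y=(D^2u,A)\in\mathcal G$ that violates all the bounds \eqref{bounds}.

\smallskip
\emph{Step 3: Conclusion.} Extend $u-\frac12S_0(x,x)$ and $A$ periodically. The extensions are weak limits of the smooth periodic extensions of elements of $\mathcal X_0$. Hence $D^2u$ is bounded, $A=DV(D^2u)$, and $\ddiv A=0$ on $\R^3$. The functions $\pm u$ prove the theorem for $n=3$.

For $n\ge4$, take $\pm u(x)+\frac\mu2|x'|^2$ with $x'\in\R^{n-3}$. Then $DV$ is block diagonal. Its first block is a constant multiple of $A(x)$, and its second block is independent of $x'$. So \eqref{var} holds. The phase is $\pm\Theta(D^2u(x))+(n-3)\arctan\mu$. Since $\eps$ is arbitrary and the numbers $\pm\frac\pi2+(n-3)\arctan\mu$ are dense in $[-(n-2)\frac\pi2,(n-2)\frac\pi2]$, the proof is complete.
\end{proof}

We end this section by showing that other Hamiltonian variations detect these solutions.

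\begin{proposition}\label{notstat}
The graphs $L_u$ of Theorem \ref{T2} are not stationary under all compactly supported Hamiltonian flows of $\C^n$.
\end{proposition}

\begin{proof}
Write $u=\frac12S(x,x)+w$ with $w$ periodic, and let $f(x)=(x,Du(x))$. The first variation of volume along a Lipschitz field $U:\R^n\to\R^{2n}$ has density $\mathcal D(U)=\sqrt{\det g}\,g^{ij}\partial_iU\cdot\partial_jf$. Let $\zeta_R(x)=\zeta(x/R)$ be a cutoff. Test \eqref{var} with $\zeta_Rw$, divide by $R^n$, and let $R\to\infty$. This shows that $\mathcal D(0,Dw)$ has mean zero.

Suppose that $L_u$ is stationary. Let $N=S(I+S^2)^{-1}$, and use the Hamiltonian $\frac12\zeta_R(x)N(y-Sx,y-Sx)$, cut off in $y$ away from the graph. In the same way, $\mathcal D(NDw,SNDw)$ has mean zero. The difference $(0,Dw)-(NDw,SNDw)$ is the projection $f^\perp$ of $f$ onto the normal space of the plane $y=Sx$. But
\[
\mathcal D(f^\perp)=\sqrt{\det g}\,g^{ij}\partial_if^\perp\cdot\partial_jf^\perp\ge|D^2w|^2/C.
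\]
Hence $D^2w=0$, which is a contradiction.
\end{proof}

\section{Regularity in two dimensions}\label{S4}

Let $n=2$, identify $\R^2$ with $\C$, and let $u$ be a critical point on $B_1$. By Theorem \ref{T1}, $u$ is analytic on any disc where $\Theta\ge0$ a.e.\ or $\Theta\le0$ a.e. In particular, we may assume that $\Theta$ does not vanish identically.

\subsection{A family of quasiregular maps}
A map $f\in W^{1,2}_{\mathrm{loc}}$ is quasiregular if $|Df|^2\le C\det Df$ a.e. We use the following facts \cite{AIM}.
\begin{enumerate}
\item Near any point $z_0$, a nonconstant quasiregular map has the form $f(z_0)+h^d$, where $h$ is quasiconformal, $h(z_0)=0$, and $d\ge1$ is an integer. We call $z_0$ a \emph{branch point} if $d\ge2$, that is, if $f$ is not injective near $z_0$.
\item Quasiconformal maps are locally quasisymmetric.
\item Suppose nonconstant quasiregular maps $f_j$ converge uniformly near $z_0$ to a quasiregular map that is injective near $z_0$. Then all $f_j$ with $j$ large are injective on a fixed neighborhood of $z_0$.
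\end{enumerate}
The last fact is Hurwitz's theorem. It follows from (1) and the stability of the degree.

Apply Lemma \ref{adj} with $c=0$. Equation \eqref{adjeq} is the Saint-Venant compatibility condition for the symmetric matrix $e=\Theta\operatorname{cof}a$. Hence $e$ is the symmetric part of $D\Phi$ for some $\Phi\in W^{1,2}(B_1;\C)$. For $t\in\R$ set $\Phi_t(z)=\Phi(z)+itz$. With $\omega=\frac12\operatorname{curl}\Phi$,
\[
\det D\Phi_t=\Theta^2\det a+(\omega+t)^2,\qquad|D\Phi_t|^2=\Theta^2|a|^2+2(\omega+t)^2.
\]
So every $\Phi_t$ is quasiregular and nonconstant. Let
\[
\mathcal Z=\{(z,t)\in B_1\times\R\mid z\text{ is a branch point of }\Phi_t\}.
\]

\begin{lemma}\label{branch}
The part of $\mathcal Z$ lying over any compact subset of $B_1$ is compact. If $z_0$ is not a branch point of any $\Phi_t$, then $u$ is analytic near $z_0$.
\end{lemma}

\begin{proof}
The maps $\Phi_t/(1+|t|)$ extend to a continuous family on $t\in[-\infty,\infty]$, equal to $\pm iz$ at $t=\pm\infty$. The first statement now follows from (3).

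For the second, (3) and the compactness of $[-\infty,\infty]$ give a disc $B$ about $z_0$ on which every $\Phi_t$ is injective. This means that
\[
\operatorname{Re}\frac{\Phi(z)-\Phi(z')}{z-z'}\ne0\qquad\text{for all distinct }z,z'\in B.
\]
The set of such pairs is connected, so the sign is constant. Thus $\Phi$ or $-\Phi$ is monotone on $B$. It follows that $e$, and hence $\Theta$, is nonnegative a.e.\ or nonpositive a.e.\ in $B$.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}
\begin{proof}
Let $\Sigma\subset B_1$ be the complement of the largest open set on which $u$ is analytic, and suppose $\Sigma\ne\emptyset$. By Lemma \ref{branch}, $t(z)=\min\{t\mid(z,t)\in\mathcal Z\}$ is a real valued lower semicontinuous function on $\Sigma$. By Baire's theorem it has a point of continuity. We translate this point to the origin. After adding an affine map $it'z+z'$ to $\Phi$, we may assume $t(0)=0$ and $\Phi(0)=0$. Since $0\in\Sigma$, Proposition \ref{epsreg} in case (ii) gives
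\begin{equation}\label{nondeg}
\fint_{B_r}|\Theta|>\eps_0\qquad\text{for all small }r.
\end{equation}

We claim that $0$ is isolated in $\Sigma$. Otherwise, take $z_j\in\Sigma\setminus\{0\}$ with $r_j=|z_j|\to0$, and let $M_j=\max_{|z|\le r_j}|\Phi|$. By \eqref{nondeg} and the Caccioppoli inequality for quasiregular maps,
\[
\eps_0\le C\Big(\fint_{B_{r_j/2}}|D\Phi|^2\Big)^{1/2}\le C\frac{M_j}{r_j}.
\]
Write $\Phi=h^d$ near $0$ as in (1). By quasisymmetry, a subsequence of $M_j^{-1/d}h(r_jz)$ converges locally uniformly to a quasiconformal map $h_\infty$ of $\C$ with $h_\infty(0)=0$. Since $t(z_j)\to0$ and $r_j/M_j$ is bounded,
\[
M_j^{-1}\Phi_{t(z_j)}(r_jz)\longrightarrow h_\infty(z)^d
\]
locally uniformly. Each map on the left has a branch point $z_j/r_j$ on the unit circle, while the limit is locally injective away from $0$. This contradicts (3) and proves the claim.

So $u$ is analytic in a punctured disc about $0$. There $\Theta$ is a bounded solution of the uniformly elliptic equation $\partial_i(\sqrt{\det g}\,g^{ij}\partial_j\Theta)=0$. A point has capacity zero, so $\Theta$ is a weak solution in the whole disc. By the De Giorgi-Nash theorem it is continuous at $0$, and $\Theta(0)\ne0$ by \eqref{nondeg}. Thus $\Theta$ has one sign near $0$, and Theorem \ref{T1} gives $0\notin\Sigma$. This contradiction shows that $\Sigma$ is empty.

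Finally, $\Theta$ now solves \eqref{geo} in $B_1$, so its H\"older norm in $B_{3/4}$ is controlled by $\|D^2u\|_{L^\infty}$. Every point of $B_{1/2}$ is therefore the center of a disc of controlled radius on which either $|\Theta|\le\eps_0$ or $\Theta$ has one sign. Proposition \ref{epsreg} in the first case, and Theorem \ref{T1} in the second, give \eqref{est}.
\end{proof}

\begin{thebibliography}{BCW}

\bibitem[AN]{AN} G. Alessandrini and V. Nesi, \emph{Beltrami operators, non-symmetric elliptic equations and quantitative Jacobian bounds}, Ann. Acad. Sci. Fenn. Math. \textbf{34} (2009).

\bibitem[AIM]{AIM} K. Astala, T. Iwaniec, and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem[Ba]{Ba} P. Bauman, \emph{Positive solutions of elliptic equations in nondivergence form and their adjoints}, Ark. Mat. \textbf{22} (1984).

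\bibitem[Bh]{Bh} A. Bhattacharya, \emph{Regularity for Hamiltonian stationary equations in $\R^n_{n\le4}$}, arXiv:2504.18013.

\bibitem[BCW]{BCW} A. Bhattacharya, J. Chen, and M. Warren, \emph{Regularity of Hamiltonian stationary equations in symplectic manifolds}, arXiv:2108.00325.

\bibitem[BO]{BO} A. Bhattacharya and W. J. Ogden, \emph{Optimal regularity for H\"older continuous Hamiltonian stationary Lagrangian graphs}, arXiv:2510.22756.

\bibitem[BOS]{BOS} A. Bhattacharya, G. Orriols, and A. Skorobogatova, \emph{Sharp partial regularity of Hamiltonian stationary and special Lagrangian graphs}, arXiv:2608.27324.

\bibitem[BS]{BS} A. Bhattacharya and A. Skorobogatova, \emph{Variational integrals on Hessian spaces: partial regularity for critical points}, Nonlinear Anal. (2025).

\bibitem[BW]{BW} A. Bhattacharya and M. Warren, \emph{Interior Schauder estimates for the fourth order Hamiltonian stationary equation in two dimensions}, Proc. Amer. Math. Soc. \textbf{147} (2019).

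\bibitem[CC]{CC} L. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, American Mathematical Society, 1995.

\bibitem[CNS]{CNS} L. Caffarelli, L. Nirenberg, and J. Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations I. Monge-Amp\`ere equation}, Comm. Pure Appl. Math. \textbf{37} (1984).

\bibitem[CW]{CW} J. Chen and M. Warren, \emph{On the regularity of Hamiltonian stationary Lagrangian submanifolds}, Adv. Math. \textbf{343} (2019); arXiv:1611.02641.

\bibitem[DS]{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. \textbf{170} (2009).

\bibitem[Di]{Di} Q. Ding, \emph{Hamiltonian stationary Lagrangian currents in Ricci-flat K\"ahler manifolds}, arXiv:2609.14444.

\bibitem[FS]{FS} E. Fabes and D. Stroock, \emph{The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations}, Duke Math. J. \textbf{51} (1984).

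\bibitem[HL]{HL} R. Harvey and H. B. Lawson Jr., \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982).

\bibitem[HMT]{HMT} J. Hirsch, C. Mooney, and R. Tione, \emph{On the Lawson-Osserman conjecture}, Invent. Math. (2026).

\bibitem[Ki]{Ki} B. Kirchheim, \emph{Rigidity and geometry of microstructures}, Habilitation thesis, Leipzig, 2003.

\bibitem[LO]{LO} H. B. Lawson Jr. and R. Osserman, \emph{Non-existence, non-uniqueness and irregularity of solutions to the minimal surface system}, Acta Math. \textbf{139} (1977).

\bibitem[MS]{MS} S. M\"uller and V. \v Sver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. \textbf{157} (2003).

\bibitem[Oh]{Oh} Y.-G. Oh, \emph{Volume minimization of Lagrangian submanifolds under Hamiltonian deformations}, Math. Z. \textbf{212} (1993).

\bibitem[Sz]{Sz} L. Sz\'ekelyhidi Jr., \emph{The regularity of critical points of polyconvex functionals}, Arch. Ration. Mech. Anal. \textbf{172} (2004).

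\bibitem[Ta]{Ta} G. Talenti, \emph{Equazioni lineari ellittiche in due variabili}, Matematiche (Catania) \textbf{21} (1966).

\bibitem[Yu]{Yu} Y. Yuan, \emph{Global solutions to special Lagrangian equations}, Proc. Amer. Math. Soc. \textbf{134} (2006).

\end{thebibliography}

\end{document}
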